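\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}

\title{Morse index and the critical dimension for chattering\\ in generic time-optimal problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Morse index estimate for time-optimal trajectories of $\dot q=f(q)+ug(q)$, $|u|\le1$, which requires no regularity of the control. We use it to prove that for a generic pair $(f,g)$ on a three-dimensional manifold every time-optimal trajectory has finitely many switchings, with a locally uniform bound. In every dimension $n\ge4$ we find an open set of pairs having a time-optimal trajectory with infinitely many switchings. This answers the questions on generic systems in Problem~I of Agrachev's list of open problems.
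\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper uses the second variation to decide in which dimensions the time-optimal trajectories of a generic single-input system are piecewise smooth.

Three examples show what can happen. A particle on a line with bounded acceleration is steered fastest by a control that switches at most once. Fuller's problem~\cite{Fuller}, written as
\[
\dot x_0=1-\tfrac12x_2^2,\qquad \dot x_1=u,\qquad \dot x_2=x_1,\qquad |u|\le1,
\]
has time-optimal trajectories whose switchings accumulate in finite time. This behaviour is called \emph{chattering}. Finally, Sussmann observed that any measurable control is time-optimal for some smooth system~\cite{Sussmann86}. Among smooth systems, regularity can therefore be expected only for generic ones.

The maximum principle admits extremals with arbitrarily many switchings in a short time, and the natural way to discard them is to show that their Morse index is large. Agrachev, Baranzini and Beschastnyi~\cite{ABB} bound the index from below by cutting an extremal into pieces and adding up their contributions. They assume the strong Legendre condition and a smooth space of admissible variations. Neither is available here. Moreover, the natural places to cut are the switching times, and these are not known in advance to form a finite set.

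\subsection{Problem statement}

Let $f,g$ be smooth vector fields on an $n$-dimensional manifold $M$, and consider
\begin{equation}\label{eq:system}
\dot q=f(q)+ug(q),\qquad u\in L^\infty([0,T],[-1,1]).
\end{equation}

\begin{definition}
A trajectory is \emph{time-optimal} if no trajectory joins the same endpoints in less time. A time $t\in(0,T)$ is a \emph{switching time} if there is no neighbourhood of $t$ on which $u$ agrees almost everywhere with a smooth function.
\end{definition}

Problem~I.A of~\cite{Agrachev} contains two questions about generic pairs $(f,g)$. The first is singled out there as the most interesting part of Problem~I.
\begin{enumerate}
\item If $n=3$, does every time-optimal trajectory have finitely many switchings? Is their number bounded near every point?
\item Starting from some dimension, are there time-optimal trajectories with accumulating switchings that no small perturbation of the system can eliminate?
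\end{enumerate}

We use the bracket $[X,Y]=DY\,X-DX\,Y$, fix an auxiliary Riemannian metric, and set
\[
X_\pm=f\pm g,\qquad k=[f,g],\qquad \alpha=\frac{1+u}2,\qquad\beta=\frac{1-u}2,
\]
so that $\dot q=\alpha X_++\beta X_-$. For a vector field $Z$ let $h_Z(\lambda)=\langle\lambda,Z\rangle$. The Poisson bracket is normalized by $\{h_X,h_Y\}=h_{[X,Y]}$. We need the following functions on $T^*M$:
\begin{gather*}
h=h_g,\qquad y=h_k,\qquad A_j=h_{\ad_{X_+}^{j+1}k},\qquad B_j=h_{\ad_{X_-}^{j+1}k},\\
A=A_0,\qquad B=B_0,\qquad P=A_1,\qquad R=B_1,\qquad S=h_{[X_+,[X_-,k]]},\\
\Delta=S^2-PR,\qquad\Theta=P\{h_{X_-},\Delta\}-S\{h_{X_+},\Delta\}.
\end{gather*}
The genericity conditions in dimension three are explicit.

\begin{assumption}\label{as:span}
For each sign, the fields $\ad_{X_\pm}^jg$, $0\le j\le5$, span the tangent space at every point.
\end{assumption}

\begin{assumption}\label{as:cubic}
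At every nonzero covector where $h=y=A=B=0$,
\[
P=0\ \Rightarrow\ SA_2\ne0,\qquad R=0\ \Rightarrow\ SB_2\ne0,\qquad\Delta=0\ \Rightarrow\ \Theta\ne0 .
\]
\end{assumption}

\begin{assumption}\label{as:rest}
Where $f$ and $g$ are linearly dependent, the fields $g,k,[f,k],[g,k]$ span the tangent space. At a zero of $X_+$ or $X_-$, the linearization of that field has simple eigenvalues, and none of them equals one third of its trace.
\end{assumption}

Given a trajectory of~\eqref{eq:system}, let $\Phi_t$ be the flow of $f+u(t)g$ from the initial time, and write $Z_t=\Phi_t^*Z$. A \emph{lift} is a curve of nonzero covectors $\lambda(t)=(\Phi_t^{-1})^*\lambda(0)$ over the trajectory. It is \emph{extremal} if $uh=|h|$ almost everywhere along it.

\begin{definition}
Let $\cV_+$ be the space of Lipschitz functions $\rho$ with $\rho(0)=\rho(T)=0$ and $|\dot\rho|\le C\beta$ for some $C$. Define $\cV_-$ in the same way with $\alpha$ in place of $\beta$. Given a lift, put $K(s,t)=\langle\lambda(0),[k_s,k_t]\rangle$. The \emph{second variations} on $\cV_+$ and $\cV_-$ are
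\begin{align*}
Q_+(\rho)&=-\int_0^T\alpha B\rho^2\,dt-2\iint_{s<t}K(s,t)\,(\alpha\rho)(s)\,(\alpha\rho)(t)\,ds\,dt,\\
Q_-(\rho)&=\phantom{-}\int_0^T\beta A\rho^2\,dt-2\iint_{s<t}K(s,t)\,(\beta\rho)(s)\,(\beta\rho)(t)\,ds\,dt .
\end{align*}
\end{definition}
An element of $\cV_+$ redistributes the time spent along $X_-$, and an element of $\cV_-$ that spent along $X_+$.

\subsection{Main results and structure of the paper}

We begin with the index estimate. It holds for all smooth pairs and all measurable controls.

\begin{thm}[Index estimate]\label{thm:index}
Every time-optimal trajectory has an extremal lift for which the negative inertia indices satisfy $\ind^-Q_+\le n$ and $\ind^-Q_-\le n$.
\end{thm}

The two main results answer the questions above.

\begin{thm}[Dimension three]\label{thm:three}
Let $n=3$. Assumptions~\ref{as:span}--\ref{as:rest} hold on an open dense set of pairs in the Whitney $C^\infty$ topology. For each such pair:
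\begin{enumerate}[(i)]
\item For every compact set there is $\delta>0$ such that a time-optimal trajectory starting in it and of duration at most $\delta$ has at most $100$ switching times. In particular, every time-optimal trajectory has finitely many.
\item Every point has a neighbourhood such that the time-optimal trajectories contained in it have a bounded number of switching times, whatever their duration.
\end{enumerate}
\end{thm}

\begin{thm}[Higher dimensions]\label{thm:four}
Let $n\ge4$.
\begin{enumerate}[(i)]
\item There is a nonempty $C^4$-open set of pairs on $M$, each having a trajectory $q:[-T,T]\to M$ with the following properties. It is the unique time-optimal trajectory between its endpoints, its control takes the values $\pm1$, and its corners accumulate at $t=0$ from both sides.
\item If $n\ge14$, then for a residual set of pairs every point of an open dense subset of $M$ is the point $q(0)$ of such a trajectory.
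\end{enumerate}
\end{thm}

The number $100$ is not optimized. The critical dimension comes from a count: the chattering in Theorem~\ref{thm:four} occurs at solutions of the seven equations $h=y=A=B=P=S=R=0$, and the projectivized cotangent bundle has dimension $2n-1$.

Generic finiteness in the plane is classical~\cite{Sussmann87,BP}. In dimension three it was studied stratum by stratum by Bressan~\cite{Bressan}, Sch\"attler~\cite{Schattler} and others, and the index method was introduced by Agrachev and Gamkrelidze~\cite{AG}. Agrachev and Sigalotti~\cite{AS} bounded the number of switchings outside a one-dimensional stratified subset of $M$, and Sigalotti~\cite{Sigalotti} treated further cases. Boarotto and Sigalotti~\cite{BS} proved that for generic pairs in any dimension the switching times form a countable set, with iterated accumulations of bounded order. To our knowledge, finiteness at all points was open for $n=3$.

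Kupka~\cite{Kupka} and Zelikin and Borisov~\cite{ZB} proved that chattering \emph{extremals} survive perturbations, and the seven equations come from their work. Lemma~\ref{lem:extremal} below is a version of their existence result, proved here together with an estimate that we need. Optimality of chattering was established in~\cite{ZB} for special classes of systems. For the extremals that survive all perturbations it is posed as open in~\cite{Agrachev}, and this is what Theorem~\ref{thm:four} adds.

Theorem~\ref{thm:index} is assembled from known ideas: variations of time~\cite{AG,AB}, the Goh transformation~\cite{Goh}, and Arutyunov's penalization argument for multipliers of bounded index~\cite{Arutyunov}. Its form is chosen so that a single bang arc can be tested without knowing what the control does next to it. For a recent second-order theory of piecewise regular extremals, see~\cite{AM}.

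Section~\ref{sec:prelim} contains elementary facts on extremals and the genericity of the assumptions. Section~\ref{sec:three} proves Theorem~\ref{thm:three}, using only the statement of Theorem~\ref{thm:index}. Section~\ref{sec:four} proves Theorem~\ref{thm:four} and is independent of Section~\ref{sec:three}. Theorem~\ref{thm:index} is proved in Section~\ref{sec:index}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The switching function}

Along a lift, $\dot h_Z=h_{[f+ug,Z]}$. Since $[X_-,X_+]=2k$, the Jacobi identity gives $[X_+,[X_-,k]]=[X_-,[X_+,k]]$. Hence
\begin{equation}\label{eq:chain}
\dot h=y,\qquad\dot y=\alpha A+\beta B,\qquad\dot A=\alpha P+\beta S,\qquad\dot B=\alpha S+\beta R .
\end{equation}

A \emph{positive} (\emph{negative}) \emph{arc} is a maximal open subinterval of $(0,T)$ on which $u=1$ ($u=-1$) almost everywhere. An arc is \emph{interior} if neither $0$ nor $T$ is one of its endpoints. A zero of $h$ in $(0,T)$ is \emph{transversal} if $y\ne0$ there. Along an extremal lift, such a zero is the common endpoint of two arcs of opposite signs.

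We will use two symmetries. \emph{Reflection} replaces $(g,u)$ by $(-g,-u)$. It exchanges the two kinds of arcs and sends $(h,A,B,P,S,R)$ to $-(h,B,A,R,S,P)$. \emph{Reversal} replaces $(t,f,g,\lambda)$ by $(T-t,-f,-g,-\lambda)$. It preserves the values of $u,h,A,B$ and changes the signs of $y,P,S,R$.

\begin{lemma}\label{lem:arcs}
Along an extremal lift the following hold.
\begin{enumerate}[(i)]
\item Let $I=(t_1,t_2)$ be an interior arc and $y_i=|y(t_i)|$. Then $h(t_1)=h(t_2)=0$, and for some $\tau\in I$
\begin{align*}
-\int_IA&=y_1+y_2,&y_1-y_2&=\tfrac16P(\tau)|I|^2&&\text{if $I$ is positive,}\\
\int_IB&=y_1+y_2,&y_1-y_2&=-\tfrac16R(\tau)|I|^2&&\text{if $I$ is negative.}
\end{align*}
\item Almost everywhere on $\{y=0\}$ we have $\alpha(A-B)=-B$ and $\beta(A-B)=A$.
\item On an open interval that meets no arc, $h\equiv0$ and $|A|+|B|=|A-B|$. At every switching time in such an interval, $A=B=0$.
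\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $I$ be positive. Then $h\ge0$ on $I$, and $h$ vanishes at the endpoints by maximality. So $y(t_1)\ge0\ge y(t_2)$, which gives the first identity. The second follows from
\[
0=\int_Iy=\frac{|I|}2\big(y(t_1)+y(t_2)\big)-\frac12\int_I(t-t_1)(t_2-t)P\,dt .
\]
Negative arcs follow by reflection.

(ii) The Lipschitz function $y$ has zero derivative almost everywhere on its zero set.

(iii) Every time with $h\ne0$ lies in an arc. So $h\equiv y\equiv0$ on the interval, and (ii) gives the identity for $|A|+|B|$. Where $A\ne B$, the control $\alpha=B/(B-A)$ is a smooth function of $\lambda$. There $\lambda$ solves a smooth differential equation, so $u$ is smooth.
\end{proof}

The next lemma is a form of P\'olya's factorization of a linear differential operator.

\begin{lemma}\label{lem:rolle}
Let $b_0,\dots,b_d$ be Lipschitz functions on an interval $J$. Suppose that $b_d$ has no zeros and that $|\dot b_j-b_{j+1}|\le C|b_0|$ almost everywhere for $j<d$. If $|J|$ is small enough in terms of $C$ and $d$, then $b_0$ has at most $d$ zeros.
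\end{lemma}

\begin{proof}
The vector $b=(b_0,\dots,b_{d-1})$ solves $\dot b=Hb+b_de$, where $e$ is the last basis vector and $H(t)$ is the upper shift matrix plus a bounded lower triangular matrix. On a short interval the fundamental matrix of $H$ is close to the identity. It therefore factors as $LU$, with $L$ lower unitriangular, $U$ upper triangular, and both Lipschitz. The vector $v=L^{-1}b$ has $v_0=b_0$ and solves $\dot v=Nv+b_de$, where
\[
N=L^{-1}HL-L^{-1}\dot L=\dot UU^{-1}.
\]
The middle expression is the shift plus a lower triangular matrix, and the last one is upper triangular. Hence $\dot v_j=N_{jj}v_j+v_{j+1}$, with $v_d=b_d$. Rolle's theorem for $v_j\exp(-\int N_{jj})$ puts a zero of $v_{j+1}$ between any two zeros of $v_j$.
\end{proof}

\subsection{Generic pairs in dimension three}

\begin{lemma}\label{lem:generic}
If $n=3$, Assumptions~\ref{as:span}--\ref{as:rest} hold on an open dense set of pairs.
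\end{lemma}

\begin{proof}
The $5$-jets at a point $q$ which violate an assumption form a closed semialgebraic set, independent of coordinates. By Thom's transversality theorem it suffices to show that this set has codimension at least $4$.

\emph{Assumption~\ref{as:span}.} Use the jets of $X_+$ and $g$ as independent variables. If $X_+(q)\ne0$, then $\ad_{X_+}^jg(q)$ is the $j$-th derivative of $g$ in the direction $X_+(q)$, plus terms with lower derivatives of $g$. The six vectors can thus be varied freely, and the $3\times6$ matrices of rank at most $2$ have codimension $4$. The condition $X_+(q)=0$ has codimension $3$. Under it the vectors are $(-DX_+)^jg(q)$, and failure to span is one more condition. The same applies to $X_-$.

\emph{Assumption~\ref{as:rest}.} Violating the second sentence adds a nontrivial algebraic condition to $X_\pm(q)=0$. For the first sentence, suppose that $g(q)\ne0$ and that $V=f+u_0g$ vanishes at $q$ for some $u_0\in\R$. This has codimension $2$. With $L=DV(q)$ we have, at $q$,
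\begin{equation}\label{eq:rest}
k=-Lg,\qquad[V,k]=L^2g,\qquad[g,k]=-D^2V(g,g)+\text{terms not involving }D^2V .
\end{equation}
The triple $g,Lg,L^2g$ has rank $1$ under two further conditions, and rank $2$ under one. In the latter case one more condition puts $[g,k]$ in its span. The remaining possibility $g(q)=0$ has codimension $3$. There too failure to span is a further condition, as shown by $f=\partial_1$, $g=x_1^2\partial_1+x_1\partial_2+x_2\partial_3$ at the origin.

\emph{Assumption~\ref{as:cubic}.} By the previous paragraph we may suppose that the vectors $X_\pm(q)$ are independent. Fix them, and let $\partial_\pm$ be the corresponding constant directional derivatives. Applying $\ad_{X_+}$ to $[X_+,X_-]$ $i$ times and $\ad_{X_-}$ $j$ times, in any order, gives
\[
\partial_+^{i+1}\partial_-^jX_--\partial_+^i\partial_-^{j+1}X_++\text{terms with derivatives of lower order}.
\]
So for fixed $\lambda\ne0$, the numbers $y,A,B,P,S,R,A_2,B_2$ are part of a coordinate system on the remaining jet variables. If $P\ne0$, the equation $\Delta=0$ determines $R$. The equation $\Theta=0$ then determines $B_2$, since $\Theta+P^2B_2$ does not involve $\partial_+\partial_-^3X_-$. If $P=0$, the equation $\Delta=0$ gives $S=0$. Each way of violating the assumption therefore imposes five independent conditions besides $h=0$. The lines $[\lambda]$ with $h=0$ form a one-parameter family, so the codimension is at least $4$.
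\end{proof}

\section{Applications of the index estimate and proof of Theorem~\ref{thm:three}}\label{sec:three}

In this section $n=3$ and Assumptions~\ref{as:span}--\ref{as:rest} hold. Time-optimal trajectories carry the lift given by Theorem~\ref{thm:index}, normalized by $|\lambda(0)|=1$.

\subsection{Unstable arcs}

The field $k_t$ is Lipschitz in $t$ in the $C^1$ norm, and $K(t,t)=0$. So for initial points in a compact set and small $s,t$,
\begin{equation}\label{eq:kernel}
|K(s,t)|\le C|t-s| .
\end{equation}
Call an interior arc $I$ \emph{$c$-unstable} if it is positive and $\int_IB\ge c|I|^2$, or negative and $\int_IA\le-c|I|^2$. This notion is invariant under reflection and reversal.

\begin{lemma}\label{lem:unstable}
For every compact set and every $c>0$ there is $\delta>0$ such that a time-optimal trajectory starting in that set, with $T\le\delta$, has at most three $c$-unstable arcs of each sign.
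\end{lemma}

\begin{proof}
Suppose that $I_1,\dots,I_4$ are positive and $c$-unstable. The formula for $Q_+$ defines a continuous form on $L^2$, and by~\eqref{eq:kernel}
\[
Q_+\Big(\sum x_j\mathbf 1_{I_j}\Big)\le-c\sum x_j^2|I_j|^2+CT\Big(\sum|x_j||I_j|\Big)^2\le-(c-4CT)\sum x_j^2|I_j|^2 .
\]
This is negative definite for small $T$. By maximality of $I_j$, the function $\beta$ has positive integral over every interval adjoining $I_j$ on the left or on the right. Extend the function $1$ on $I_j$ down to $0$ by normalized primitives of $\beta$ on two short adjoining intervals. This approximates $\mathbf 1_{I_j}$ in $L^2$ by elements of $\cV_+$. Hence $\ind^-Q_+\ge4$, contrary to Theorem~\ref{thm:index}. Negative arcs are treated with $Q_-$.
\end{proof}

\subsection{Short trajectories}

\begin{prop}\label{prop:local}
Every unit covector $\bar\lambda$ has a neighbourhood and a number $\delta>0$ such that a time-optimal trajectory with $\lambda(0)$ in this neighbourhood and $T\le\delta$ has at most $100$ switching times.
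\end{prop}

\begin{proof}
A bar denotes the value at $\bar\lambda$. The positive constants $c,C$ depend only on the system and on $\bar\lambda$. By shrinking the neighbourhood and $\delta$, we keep all our functions as close to their barred values as we wish, and $\eps$ denotes a bound that can be made arbitrarily small in this way. If $\bar h\ne0$ or $\bar y\ne0$, there is at most one switching time. So let $\bar h=\bar y=0$.

The proof rests on a good choice of $\theta>0$ in the function
\[
D=\theta A+B,\qquad\dot D=\alpha(\theta P+S)+\beta(\theta S+R).
\]

\emph{A counting argument.} Restrict the trajectory to an open interval $J_0$ such that
\begin{equation}\label{eq:D}
D>0\text{ on }J_0,\qquad\int_ID\ge c|I|^2\quad\text{for all intervals }I\subset J_0 .
\end{equation}
An interior positive arc has $\int_IA\le0$, so $\int_IB\ge\int_ID$ and the arc is $c$-unstable. There are thus at most three of them. The positive arcs have at most $8$ endpoints in $J_0$ and leave at most $4$ complementary open intervals $J$. On each $J$ we have $h\le0$, so $y=0$ wherever $h=0$. By Lemma~\ref{lem:arcs}(ii),
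\begin{equation}\label{eq:alpha}
\alpha=0\quad\text{or}\quad\alpha(A-B)=-B\qquad\text{almost everywhere on }J .
\end{equation}
Call a negative arc \emph{tangent} if its closure lies in some $J$. Both endpoints of a tangent arc are double zeros of $h$. By Rolle's theorem it contains two zeros of $B=\ddot h$ and a zero of $R=\dot B$.

Suppose that each $J$ contains at most one tangent arc. Then each $J$ contains at most $4$ endpoints of arcs. As $D>0$, Lemma~\ref{lem:arcs}(iii) excludes other switching times. So $J_0$ contains at most $8+16=24$ of them.

\medskip
\emph{Case 1: $(\bar A,\bar B)\ne(0,0)$.} Choose $\theta>0$ with $\bar D\ne0$. After a reflection, which replaces $\theta$ by $1/\theta$, we may suppose $\bar D>0$. Then~\eqref{eq:D} holds on $(0,T)$. If $\bar B\ne0$, there are no tangent arcs. If $\bar B=0$, then $\bar A>0$, and~\eqref{eq:alpha} gives $\alpha\le C|B|$ on $J$. Hence $|\dot B_j-B_{j+1}|\le C|B_0|$ there for $j\le2$. By Assumption~\ref{as:span}, $\bar B_d\ne0$ for some $d\le3$. By Lemma~\ref{lem:rolle}, $B$ has at most three zeros in $J$, so $J$ contains at most one tangent arc. The bound is $24$.

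\medskip
From now on $\bar A=\bar B=0$.

\medskip
\emph{Case 2: $(\theta\bar P+\bar S)(\theta\bar S+\bar R)>0$ for some $\theta>0$.} Now $D$ is monotone and $|\dot D|\ge c$. Cut $(0,T)$ at the zero of $D$, if there is one. After a possible reflection, each piece satisfies~\eqref{eq:D}. If $\bar R\ne0$, the piece has no tangent arcs.

Let $\bar R=0$. By Assumption~\ref{as:cubic}, $\bar S\bar B_2\ne0$. After a reversal we may suppose $\bar S>0$, and then $\dot D\ge c$. Suppose that $J$ contains a tangent arc $(t_1,t_2)$. On it,
\[
h(t)=\tfrac1{24}B_2(\tau)(t-t_1)^2(t-t_2)^2
\]
for some $\tau=\tau(t)$, so $\bar B_2<0$. Thus $B$ is strictly concave on the arc, and $R(t')<0$ at its second zero $t'$. We claim that $B$ has no zero in $J$ after $t'$.

Since $\dot R\le\beta B_2+C\alpha$, we can fix $\kappa>0$ such that $\alpha\le\theta\kappa$ implies $\dot R<0$. Also $\dot B=\alpha S+\beta R\ge-\eps$, so $B+\kappa D$ is increasing. It is therefore positive after $t'$. Suppose that $t''\in J$ is the next zero of $B$. On $(t',t'')$ we have $B<0$ and $A\ge D/\theta$, so~\eqref{eq:alpha} gives
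\[
\alpha\le\theta|B|/D\le\theta\kappa .
\]
Hence $R\le R(t')<0$ on this interval. The first inequality also shows that $\alpha\to0$ as $t\to t''$, outside a null set. So $\dot B<0$ almost everywhere just before $t''$, which contradicts $B<0=B(t'')$. This proves the claim. Each $J$ contains at most one tangent arc, and the bound is $2\cdot24+1=49$.

\medskip
Let us see what is left. If $\bar R=0$ or $\bar P=0$, then $\bar S\ne0$, and Case~2 applies with $\theta$ small or large, respectively. It also applies if $\bar S\bar R>0$ or $\bar S\bar P>0$, and if $\bar S=0$ and $\bar P\bar R>0$. If $\bar P$ and $\bar R$ both have the sign opposite to that of $\bar S\ne0$, it applies with any $\theta$ strictly between $-\bar S/\bar P$ and $-\bar R/\bar S$, unless these numbers coincide. Only Cases~3 and~4 below remain. In both of them $\bar P\bar R\ne0$, and we fix $c_0>0$ with $|P|,|R|\ge6c_0$.

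\medskip
\emph{Case 3: $\theta\bar P+\bar S=\theta\bar S+\bar R=0$ for some $\theta>0$.} Here $|\dot D|\le\eps$. Let two interior arcs $I_+$ and $I_-$, of the indicated signs, meet at a time $t^*$. By Lemma~\ref{lem:arcs}(i),
\begin{align*}
D(t^*)\ge0\quad&\Rightarrow\quad\int_{I_+}B=\int_{I_+}D-\theta\int_{I_+}A\ge(\theta c_0-\eps)|I_+|^2,\\
D(t^*)\le0\quad&\Rightarrow\quad\theta\int_{I_-}A=\int_{I_-}D-\int_{I_-}B\le-(c_0-\eps)|I_-|^2 .
\end{align*}
So every transversal zero is an endpoint of a $c$-unstable arc or of a non-interior arc. There are at most $14$ such zeros. By Lemma~\ref{lem:arcs}(i), every interior arc has a transversal endpoint. Hence there are at most $28$ interior arcs, $58$ endpoints of arcs in $(0,T)$, and $29$ complementary intervals.

We show that $A=B=0$ at most once on a complementary interval, which gives the bound $58+29=87$. Put $e=A-B$ and $E=e^2/2$. By Lemma~\ref{lem:arcs}(ii),(iii) and~\eqref{eq:chain}, on that interval
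\[
\dot E=A(S-R)-B(P-S),\qquad|\ddot E-\Delta|\le C|e| .
\]
Write $\Delta_\pm=\{h_{X_\pm},\Delta\}$. Since $\bar P\ne\bar S$, we can substitute $\alpha=(\dot A-S)/(P-S)$ in $\dot\Delta=\alpha\Delta_++\beta\Delta_-$. It follows that
\[
F=\Delta-\frac{\Delta_+-\Delta_-}{P-S}\,A\qquad\text{satisfies}\qquad\Big|\dot F-\frac\Theta{P-S}\Big|\le C|A| .
\]
As $\bar\Delta=0$, Assumption~\ref{as:cubic} gives $\bar\Theta\ne0$. Thus $F$ is monotone, $c\le|\dot F|\le C$, and $|\ddot E-F|\le C|e|$.

Suppose that $A=B=0$ at both ends of a subinterval $I$ of length $a>0$ and midpoint $t_0$. Then $E$ and $\dot E$ vanish at both ends, so
\[
\int_I\ddot E=\int_I(t-t_0)\ddot E=0 .
\]
On $I$ we have $|e|\le Ca$. The first equality then gives $|F|\le Ca$. Hence $|\ddot E|\le Ca$, so $E\le Ca^3$ and $|e|\le Ca^{3/2}$. The second equality now gives
\[
\frac{ca^3}{12}\le\Big|\int_I(t-t_0)F\Big|\le Ca^{7/2},
\]
which is impossible for small $\delta$.

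\medskip
\emph{Case 4: $\bar S=0$ and $\bar P\bar R<0$.} After a reversal, $\bar P>0>\bar R$. By Lemma~\ref{lem:arcs}(i), $|y|\ge c_0|I|^2$ at the left endpoint of each interior arc $I$. So each interior arc is immediately preceded by an arc of the opposite sign.

We claim that the first of any three consecutive interior arcs is $c_0/2$-unstable. Reflection preserves the present case, so we may take them to be a positive arc $(t_1,t_2)$ of length $a$, a negative arc $(t_2,t_3)$ of length $b$, and a positive arc starting at $t_3$. On the third arc $A$ increases and has nonpositive integral, so $A(t_3)\le0$. On the second, $|\dot A|=|S|\le\eps$, so $A(t_2)\le\eps b$. Taylor's formula at $t_2$ for $h(t_1)=0$ gives
\[
|y(t_2)|=\tfrac16P(\tau)a^2-\tfrac12A(t_2)a\ge c_0a^2-\eps ab .
\]
Averaging with $|y(t_2)|\ge c_0b^2$, we get $|y(t_2)|\ge(c_0-\eps)ab$. On the second arc $B$ decreases and has integral at least $|y(t_2)|$, so $B(t_2)\ge(c_0-\eps)a$. On the first arc $|\dot B|\le\eps$, so $B\ge(c_0-2\eps)a$ there. This proves the claim.

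All interior arcs but at most two are the last of three consecutive interior arcs. By Lemma~\ref{lem:unstable} there are at most $8$ interior arcs, and so at most $18$ endpoints of arcs in $(0,T)$. Finally, $A-B$ is strictly increasing by~\eqref{eq:chain}, so Lemma~\ref{lem:arcs}(iii) allows at most one more switching time.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

Genericity is Lemma~\ref{lem:generic}. Part (i) follows from Proposition~\ref{prop:local}, because the unit covectors over a compact set form a compact set and pieces of time-optimal trajectories are time-optimal.

Suppose that (ii) fails at $\bar q$. Then there are time-optimal trajectories $q_j$ on $[0,T_j]$ which converge uniformly to $\bar q$ and whose numbers of switching times tend to infinity. By (i), $T_j\to\infty$. Integrating~\eqref{eq:system} over $[0,1]$ shows that $f+u_0g$ vanishes at $\bar q$ for some $|u_0|\le1$. By Assumption~\ref{as:span}, $g(\bar q)\ne0$. So the lengths of the arcs on which $u\ne u_0$ tend to zero uniformly.

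Choose coordinates in which $g$ is constant, and let $L=Df(\bar q)$. The lifts solve $\dot\lambda_j=-\lambda_jDf(q_j)$, and $Df(q_j)\to L$ uniformly. For any $s_j\in[0,T_j]$, a subsequence of $\lambda_j(s_j+t)/|\lambda_j(s_j)|$ converges to $\bar\lambda e^{-tL}$ with $|\bar\lambda|=1$, locally uniformly on at least a half-line. On that domain the function
\[
\bar h(t)=\bar\lambda e^{-tL}g
\]
is nonpositive if $u_0\ne1$ and nonnegative if $u_0\ne-1$.

\emph{Suppose $|u_0|<1$.} Then $\bar h\equiv0$, so $\bar\lambda$ annihilates $g,Lg,L^2g$. By~\eqref{eq:rest} and Assumption~\ref{as:rest}, the number $e=\langle\bar\lambda,[g,k]\rangle$ is nonzero, and $\bar A=(1-u_0)e$, $\bar B=-(1+u_0)e$. The times $s_j$ were arbitrary. So for large $j$, the functions $A$ and $B$ have constant opposite signs on $[0,T_j]$, and $|A|,|B|\ge c|\lambda_j|$.

If $A>0>B$, Lemma~\ref{lem:arcs} allows no interior arc and at most two switching times, a contradiction. If $A<0<B$, then by~\eqref{eq:kernel} there are $\delta,c'>0$, independent of $j$, such that $Q_+(\rho)\le-c'\int\alpha\rho^2$ for all $\rho$ supported in $[0,\delta]$. Divide $[0,\delta]$ into twelve equal parts. For large $j$ all arcs are short, so both $\alpha$ and $\beta$ have positive integral over each part. We obtain four elements of $\cV_+$, each supported on its own three consecutive parts and equal to $1$ on the middle one. Then $\ind^-Q_+\ge4$, again a contradiction.

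\emph{Suppose $|u_0|=1$.} After a reflection, $u_0=1$. Let $s_j$ be a median switching time. By (i), both $s_j$ and $T_j-s_j$ tend to infinity. So $\bar h\ge0$ on $\R$ and $\bar h(0)=0$. By Assumption~\ref{as:span}, $g$ is a cyclic vector of $L$, so $\bar h\not\equiv0$.

If $L$ had a pair of non-real eigenvalues, their real part would differ from the real eigenvalue, by Assumption~\ref{as:rest}. A nonzero oscillating term in $\bar h$ would then dominate at one end of $\R$. So $\bar h$ would be a single exponential, which has no zero. Hence the eigenvalues are real and distinct. Since $\bar h$ has a double zero, all three exponentials occur in it. As $t\to+\infty$, the direction of $\bar\lambda e^{-tL}$ therefore tends to the dominant eigencovector of $-L$. By cyclicity this covector does not annihilate $g$.

A narrow cone around that covector avoids $\{h=0\}$ and is forward invariant under every equation $\dot\lambda=-\lambda\tilde L(t)$ with $\tilde L$ uniformly close to $L$. So there is a fixed $t_0$ such that, for large $j$, no switching occurs after $s_j+t_0$. By (i), the number of switching times after $s_j$ is bounded. This contradicts the choice of $s_j$.\qed

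\section{Chattering minimizers and proof of Theorem~\ref{thm:four}}\label{sec:four}

In this section $n$ is arbitrary and $m=[g,k]$. The Jacobi identity gives
\begin{equation}\label{eq:jacobi}
[g,[f,k]]=[f,m],\qquad[g,\ad_f^2k]=[f,[f,m]]-[k,[f,k]],\qquad[k,m]=[f,[g,m]]-[g,[f,m]].
\end{equation}

\begin{prop}\label{prop:fuller}
There is an absolute constant $\eps>0$ with the following property. Let $\lambda_*\in T^*_{q_*}M$, and suppose that
\begin{enumerate}[(a)]
\item $g$ and $k$ are independent at $q_*$, and $\langle\lambda_*,f\rangle>0$;
\item $\lambda_*$ annihilates the seven fields $g,\ k,\ [f,k],\ m,\ \ad_f^2k,\ [f,m],\ [g,m]$;
\item $\langle\lambda_*,[k,[f,k]]\rangle=1$, while $|\langle\lambda_*,Z\rangle|<\eps$ for $Z=\ad_f^3k$ and for the four fields $Z=[X,[Y,m]]$ with $X,Y\in\{f,g\}$.
\end{enumerate}
Then there is a trajectory as in Theorem~\ref{thm:four}(i) with $q(0)=q_*$.
\end{prop}

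The proof occupies the next two subsections. Constants implied by $O(\cdot)$ are absolute. Constants $C$ may depend on $f,g,\lambda_*$, but not on $T$ or on the controls.

\subsection{A chattering extremal}

\begin{lemma}\label{lem:extremal}
If $\eps$ is small, there is an extremal lift on some interval $[-T_0,T_0]$ with $\lambda(0)=\lambda_*$ and with the following property. On each side of $0$ its control $\bar u$ alternates between $1$ and $-1$ at times $t_i$, $i\ge1$, where $|t_0|=T_0$ and $0<t_{i+1}/t_i\le1/3$. If $\mathcal Z$ consists of all the $t_i$ on both sides, then
\begin{equation}\label{eq:growth}
\bar u(t)h(t)\ge c_1|t|^3\dist(t,\mathcal Z)
\end{equation}
for an absolute constant $c_1>0$, which does not depend on $\eps$.
\end{lemma}

\begin{proof}
Choose $T_0$ so small that along the lift through $\lambda_*$ of any control, $|h_{[k,[f,k]]}-1|\le\eps$ and $|h_Z|\le\eps$ for the five fields $Z$ in (c). Integrating from $0$ and using (b), we get
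\begin{equation}\label{eq:small}
h_{[f,m]}=O(\eps|t|),\qquad h_{[g,m]}=O(\eps|t|),\qquad h_m=O(\eps t^2).
\end{equation}
By~\eqref{eq:jacobi},
\[
\dot y=h_{[f,k]}+uh_m,\qquad\dot h_{[f,k]}=h_{\ad_f^2k}+uh_{[f,m]},\qquad\dot h_{\ad_f^2k}=-u+O(\eps).
\]
Therefore
\begin{equation}\label{eq:model}
h=H_u+O(\eps t^4),\qquad\dot h=\dot H_u+O(\eps|t|^3),\qquad H_u(t)=-\frac16\int_0^t(t-s)^3u(s)\,ds .
\end{equation}
These relations are invariant under $t\mapsto-t$, so we treat only $t>0$.

For a sequence $(r_i)_{i\ge0}$ in $(0,1/3]$, put $t_0=T_0$, $t_{i+1}=r_it_i$, and $u=(-1)^i$ on $(t_{i+1},t_i)$. With $\psi(x)=1-(1-x)^4$, integration gives
\[
H_u(t_i)=\frac{(-1)^it_i^4}{12}\Big(G(r_i,r_{i+1},\dots)-\frac12\Big),\qquad G(r_0,r_1,\dots)=\sum_{j\ge1}(-1)^{j-1}\psi(r_0\cdots r_{j-1}).
\]

\emph{The self-similar solution.} On constant sequences, $G(r,r,\dots)\to0$ as $r\to0$, and
\[
G(\tfrac14,\tfrac14,\dots)\ge\psi(\tfrac14)-\psi(\tfrac1{16})+\psi(\tfrac1{64})-\psi(\tfrac1{256})>0.6835-0.2276+0.0610-0.0156>\tfrac12 .
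\]
Fix $r\in(0,1/4)$ with $G(r,r,\dots)=1/2$. Let $v$ be the corresponding control on $[0,1]$, and put $H=H_v$. Then $H(rt)=-r^4H(t)$ and $H(r)=H(1)=0$. Using $H(1)=0$,
\[
-2\dot H(1)=\int_0^1s(1-s)^2v(s)\,ds\ge\frac1{12}-\frac2{32}>0 .
\]
So $\dot H(1)<0<\dot H(r)$. If $H$ vanished inside $(r,1)$, the concave quadratic polynomial $\ddot H$ would have two zeros there and be negative at both ends. This contradicts $\ddot H(r)=-r^2\ddot H(1)$. Hence $H>0$ on $(r,1)$, with simple zeros at the ends.

\emph{Its persistence.} Let $r_i=re^{x_i}$ with $|x_i|\le\omega$, where $\omega>0$ is small. Then
\[
G(r_0,r_1,\dots)=\frac12+\sum_{i\ge0}d_ix_i+O(\omega^2),\qquad d_i=\sum_{j>i}(-1)^{j-1}\chi_j,\qquad\chi_j=4r^j(1-r^j)^3 .
\]
We have $\chi_{j+1}/\chi_j\le r(1+r)^3<125/256<1/2$. So the $d_i$ alternate in sign, $|d_i|+|d_{i+1}|=\chi_{i+1}$, and
\[
d_0-\sum_{i\ge1}|d_i|=\sum_{l\ge1}(\chi_{2l-1}-2\chi_{2l})>0 .
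\]
Put $F_i(x)=12(-1)^ih(t_i)/t_i^4$. By~\eqref{eq:model}, if first $\omega$ and then $\eps$ are chosen small, we have $\pm F_i(x)>0$ whenever $x_i=\pm\omega$.

Each $F_i$ is continuous on the cube $[-\omega,\omega]^{\mathbb N}$ with the product topology. Consider the map of the cube whose $i$-th component is the point of $[-\omega,\omega]$ nearest to $x_i-F_i(x)$. By the Schauder--Tychonoff theorem it has a fixed point. By the sign condition no coordinate of this point equals $\pm\omega$, so all $F_i$ vanish there. Let $\bar u$ be the corresponding control.

The functions $\tau\mapsto(-1)^ih(t_i\tau)/t_i^4$ vanish at $r_i$ and at $1$. By~\eqref{eq:model} they differ from $H$ by $O(\omega+\eps)$ in $C^1([0,1])$. For small $\omega$ and $\eps$ they are therefore bounded below on $[r_i,1]$ by an absolute positive multiple of the distance to $\{r_i,1\}$. This is~\eqref{eq:growth}, and it shows that the lift is extremal.
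\end{proof}

\subsection{Time-optimality}

\begin{proof}[Proof of Proposition~\ref{prop:fuller}]
Let $\bar q$ be the trajectory of Lemma~\ref{lem:extremal}, restricted to $[-T,T]$ with $T$ small. Put $X=f+\bar ug$, let $\Phi_t$ be its flow from time $-T$, and let $\lambda_0=\lambda(-T)$. We work in a fixed chart, translated so that $\bar q(-T)=0$.

Let $u$ be any control on $[-T,T]$, with trajectory $q$ starting at $\bar q(-T)$. For small $T$ it stays in the chart. Set
\[
\xi(t)=\int_{-T}^t(u-\bar u),\qquad\eta(t)=\int_{-T}^t\xi,\qquad z=\Phi_T^{-1}(q(T)),\qquad\mathcal N=\int\Big(|h||\dot\xi|+\frac{\eta^2}2\Big).
\]
Integrals without limits are over $[-T,T]$. Note that $|\dot\xi|\le2$, $|\xi|\le4T$ and $|\eta|\le8T^2$. We will prove that
\begin{equation}\label{eq:main}
\langle\lambda_0,z\rangle\le-\tfrac12\mathcal N+C|z|^2 .
\end{equation}

\emph{Step 1: two Goh transformations.} Define $p(t)$ by $q(t)=e^{\xi(t)g}\circ e^{-\eta(t)k}\circ\Phi_t(p(t))$. Then $p(-T)=0$ and $\dot p=(\Phi_t^*V)(p)$, where
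\begin{align*}
V&=(e^{-\eta k})^*\big((e^{\xi g})^*X+\xi k\big)-X\\
&=\eta[X,k]-\frac{\eta^2}2[k,[X,k]]-\frac{\xi^2}2m-\frac{\xi^3}6[g,m]-\frac{\xi^4}{24}[g,[g,m]]+\frac{\xi^2\eta}2[k,m]+V' ,
\end{align*}
and $\|V'\|_{C^1}\le C(|\xi|^5+|\xi|^3|\eta|+\xi^2\eta^2+|\eta|^3)\le CT(\eta^2+\xi^4)$.

Put $\Lambda=\int(|\eta|+\xi^2)$. Then
\begin{equation}\label{eq:Lambda}
|p(t)|\le C\Lambda,\qquad\Lambda^2\le4T\int(\eta^2+\xi^4).
\end{equation}
Evaluating $\Phi_t^*V$ at $0$ instead of at $p(t)$ changes its integral by at most $C\Lambda^2$. At $0$ we have $\langle\lambda_0,\Phi_t^*Z\rangle=h_Z(\lambda(t))$. Moreover $h_{[X,k]}=\ddot h$, and by~\eqref{eq:jacobi}, $h_{[k,m]}=O(\eps)$ and $h_{[k,[X,k]]}=1+O(\eps)$. Together with~\eqref{eq:small} this gives
\[
\langle\lambda_0,p(T)\rangle\le\int\Big(\eta\ddot h-\frac{\eta^2}2\Big)+\big(O(\eps)+CT\big)\int(\eta^2+t^2\xi^2+\xi^4).
\]

At the final time,
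\[
\big|z-p(T)-\xi(T)g_T(0)+\eta(T)k_T(0)\big|\le C\big(\xi(T)^2+\eta(T)^2+\Lambda^2\big).
\]
Since $g$ and $k$ are independent, for small $T$ we get
\begin{equation}\label{eq:end}
|\xi(T)|+|\eta(T)|\le C(|z|+\Lambda).
\end{equation}
Two integrations by parts and extremality give
\[
\xi(T)h(T)-\eta(T)\dot h(T)+\int\eta\ddot h=\int h(u-\bar u)=-\int|h||\dot\xi| .
\]
Combining these relations,
\begin{equation}\label{eq:step}
\langle\lambda_0,z\rangle\le-\mathcal N+\big(O(\eps)+CT\big)\int(\eta^2+t^2\xi^2+\xi^4)+C|z|^2 .
\end{equation}

\emph{Step 2: the error is controlled by $\mathcal N$.} First,
\[
\int\xi^4=\xi(T)^3\eta(T)-3\int\xi^2\eta\dot\xi\le|\xi(T)^3\eta(T)|+\frac12\int\xi^4+18\int\eta^2 .
\]
By~\eqref{eq:end} the boundary term is at most $CT^2(|z|^2+\Lambda^2)$. Using~\eqref{eq:Lambda}, for small $T$ we obtain $\int\xi^4\le O(\mathcal N)+C|z|^2$.

Next, let $J=\pm[s/2,s]$ with $s=2^{-i}T$, $i\ge0$. Put $\mu=\int_J|\dot\xi|$ and $a=\max_J|\xi|$. The interval $J$ contains at most one point of $\mathcal Z$. So the part of $J$ within distance $\mu/16$ of $\mathcal Z$ has measure at most $\mu/4$, and it carries at most half of the integral $\mu$. By~\eqref{eq:growth},
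\[
\int_J|h||\dot\xi|\ge c_1s^3\mu^2/256 .
\]
This bounds $s^3a^2$ if $a\le2\mu$. If $a>2\mu$, then $\dot\eta=\xi$ has constant sign on $J$ and $|\dot\eta|\ge a/2$, so $\int_J\eta^2\ge(a/2)^2|J|^3/12$. In both cases
\[
\int_Jt^2\xi^2\le s^3a^2=O\Big(\int_J\big(|h||\dot\xi|+\eta^2\big)\Big).
\]
Summing over $J$ gives $\int t^2\xi^2=O(\mathcal N)$. Now~\eqref{eq:step} implies~\eqref{eq:main}, once $\eps$ is a small absolute constant and $T$ is small.

\emph{Step 3: conclusion.} Suppose that a trajectory leaves $\bar q(-T)$ at time $-T$ and reaches $\bar q(T)$ at time $T-d$, where $0\le d\le2T$. Continue it with $u=0$ up to time $T$. Then $|z-d\,f_T(0)|\le Cd^2$. By (a), $\langle\lambda_0,f_T(0)\rangle=h_f(\lambda(T))\ge c>0$ for small $T$. So~\eqref{eq:main} gives
\[
cd+\tfrac12\mathcal N\le Cd^2\le2CTd .
\]
For small $T$ this forces $d=0$ and $\mathcal N=0$. Hence $\eta\equiv0$ and $u=\bar u$. Finally, $g(q_*)\ne0$, so the switchings of $\bar u$ are corners of $\bar q$.
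\end{proof}

\subsection{Proof of Theorem~\ref{thm:four}}

(i) Fix $0<\sigma<\eps$. In a chart with coordinates $x_0,\dots,x_{n-1}$, let the pair be given near the origin by
\[
g=\partial_1,\qquad f=(1-W)\partial_0+x_1\partial_2+x_2\partial_3,\qquad W=\frac{x_2^2}2+\sigma\Big(\frac{x_1^2x_3}2+\frac{x_0x_1^3}6\Big),
\]
and extend it to $M$ arbitrarily. Direct computation gives
\begin{align*}
k&=-\partial_2+\sigma\big(x_1x_3+\tfrac12x_0x_1^2\big)\partial_0,&m&=\sigma(x_3+x_0x_1)\partial_0,\\
[f,k]&=\partial_3+\big(-x_2+\sigma x_1x_2+\tfrac\sigma2x_1^2+O(|x|^3)\big)\partial_0,&[f,m]&=\big(\sigma x_1+\sigma x_2+O(|x|^2)\big)\partial_0,\\
\ad_f^2k&=\big(-x_1+O(|x|^2)\big)\partial_0,&[g,m]&=\sigma x_0\partial_0 .
\end{align*}
Consider the covectors $dx_0+p_1dx_1+p_2dx_2+p_3dx_3$ at the points $(x_0,x_1,x_2,x_3,0,\dots,0)$. Condition (b) is a system of seven equations in these seven variables. It holds at the origin, where its linear part is
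\[
\big(p_1,\ -p_2,\ p_3-x_2,\ \sigma x_3,\ -x_1,\ \sigma(x_1+x_2),\ \sigma x_0\big).
\]
This linear map is invertible. The equations involve three derivatives of the pair, so every $C^4$-close pair has a nearby solution.

At the origin (a) holds, and
\[
[k,[f,k]]=\partial_0,\qquad[g,[f,m]]=[f,[g,m]]=\sigma\partial_0,\qquad\ad_f^3k=[f,[f,m]]=[g,[g,m]]=0 .
\]
These brackets involve four derivatives. So the nearby solution, multiplied by a number close to $1$, satisfies (a)--(c), and Proposition~\ref{prop:fuller} applies.

(ii) By~\eqref{eq:jacobi}, the generator $f$, the seven elements in (b) and the six brackets in (c) span the free nilpotent Lie algebra of rank $2$ and step $5$. That algebra has dimension $14$, so they form a basis of it. Taking left-invariant fields on the corresponding group, times $\R^{n-14}$, we see that these $14$ fields are dependent only on a proper algebraic subset of the $4$-jets. By Thom's transversality theorem, for a residual set of pairs they are independent on an open dense subset of $M$.

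At such a point choose $\lambda_*$ equal to $1$ on $f$ and on $[k,[f,k]]$, and to $0$ on the other twelve fields. Proposition~\ref{prop:fuller} applies again.\qed

\section{Second variation and proof of Theorem~\ref{thm:index}}\label{sec:index}

\subsection{Computation of the second variation}

For $w=(w_+,w_-)$ close to $\bar w=(\alpha,\beta)$ in $L^\infty$, let $q_w$ solve $\dot q=w_+X_++w_-X_-$ with $q_w(0)=q(0)$. In coordinates centred at $q(0)$, define the smooth map
\[
\mathcal E(w)=\Phi_T^{-1}(q_w(T)).
\]
If $w_\pm\ge0$, then $q_w$ is a reparametrized trajectory of~\eqref{eq:system} of duration $\int_0^T(w_++w_-)$. If $w'=(\alpha',\beta')$ comes from another admissible control $u'$, then for any lift
\begin{equation}\label{eq:first}
\langle\lambda(0),D\mathcal E(\bar w)(w'-\bar w)\rangle=\int_0^Th(u'-u).
\end{equation}

\begin{lemma}\label{lem:hessian}
Let $v=(0,\dot\rho)$ with $\rho\in\cV_+$, or $v=(\dot\rho,0)$ with $\rho\in\cV_-$. If $D\mathcal E(\bar w)v=0$, then for every lift
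\[
\langle\lambda(0),D^2\mathcal E(\bar w)(v,v)\rangle=-2Q_\pm(\rho),
\]
with the corresponding sign.
\end{lemma}

\begin{proof}
By reflection it is enough to take $v=(0,\dot\rho)$, and by homogeneity we may take it small. Write $q_{\bar w+v}(t)=e^{\rho(t)X_-}\circ\Phi_t(p(t))$. Then $p(0)=0$, $p(T)=\mathcal E(\bar w+v)$, and
\[
\dot p=\alpha\,\Phi_t^*\big((e^{\rho X_-})^*X_+-X_+\big)(p)=2\alpha\rho\,k_t(p)+\alpha\rho^2[X_-,k]_t(p)+O(|\rho|^3).
\]
Put $\zeta=\alpha\rho$. The linear part of $p(T)$ is $2\int\zeta\,k_t(0)\,dt$, and its quadratic part is
\[
\int_0^T\alpha\rho^2[X_-,k]_t(0)\,dt+4\iint_{s<t}\zeta(s)\zeta(t)\,Dk_t(0)\,k_s(0)\,ds\,dt .
\]
If the linear part vanishes, the last integrand has zero integral over the whole square $[0,T]^2$. We may then replace $Dk_t\,k_s$ by $\frac12[k_s,k_t]$. Pairing the quadratic part with $\lambda(0)$ gives $-Q_+(\rho)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:index}}

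Fix finite-dimensional subspaces $W_\pm\subset\cV_\pm$ and admissible controls $u_1,\dots,u_l$, with corresponding pairs $w_1,\dots,w_l$. Consider the set of unit covectors $\lambda(0)$ whose lifts satisfy
\begin{equation}\label{eq:finite}
\ind^-Q_\pm|_{W_\pm}\le n,\qquad\int_0^Th(u_j-u)\le0\quad(j=1,\dots,l).
\end{equation}
This set is compact, and it shrinks when the data are enlarged. If it is always nonempty, then one covector satisfies~\eqref{eq:finite} for all data. Its lift is extremal and has the required indices. It remains to prove nonemptiness.

Give $\R\oplus W_+\oplus W_-$ a Euclidean norm. For $x=(x_0,\rho_+,\rho_-)$ in this space and $a\in[0,\infty)^l$, put
\[
w(x,a)=(1+x_0)\bar w+(\dot\rho_-,\dot\rho_+)+\sum_ja_j(w_j-\bar w),\qquad E(x,a)=\mathcal E(w(x,a)).
\]
On a small compact neighbourhood of $(0,0)$ both components of $w(x,a)$ are nonnegative, by the definition of $\cV_\pm$. The corresponding duration is $(1+x_0)T$. By time-optimality, $E(x,a)=0$ implies $x_0\ge0$.

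For $\nu\in\mathbb N$, let $(x^\nu,a^\nu)$ minimize
\[
x_0+\frac\nu2|E(x,a)|^2+|x|^4+|a|^2
\]
on this neighbourhood. The minimum is at most $0$. So any limit point as $\nu\to\infty$ has $E=0$ and $x_0+|x|^4+|a|^2\le0$, and must be the origin. Thus $(x^\nu,a^\nu)\to0$.

Put $\mu^\nu=-\nu E(x^\nu,a^\nu)$, regarded as a covector. For large $\nu$, the first- and second-order conditions at the minimizer give
\[
\langle\mu^\nu,\partial_{x_0}E\rangle=1+o(1),\qquad\langle\mu^\nu,\partial_{a_j}E\rangle\le o(1),\qquad\langle\mu^\nu,D_x^2E(\rho,\rho)\rangle\le o(1)|\rho|^2,
\]
the last for all $\rho\in W_\pm\cap\ker D_xE(x^\nu,a^\nu)$. The first relation bounds $|\mu^\nu|$ away from zero.

Pass to a subsequence along which $\mu^\nu/|\mu^\nu|$ converges to a unit covector $\lambda(0)$ and the two subspaces $W_\pm\cap\ker D_xE(x^\nu,a^\nu)$ converge in their Grassmannians. Their limits $W'_\pm$ have codimension at most $n$ in $W_\pm$ and lie in $\ker D_xE(0,0)$. Divide the last two relations by $|\mu^\nu|$ and pass to the limit. By~\eqref{eq:first} we get $\int h(u_j-u)\le0$, and by Lemma~\ref{lem:hessian} we get $Q_\pm\ge0$ on $W'_\pm$. This proves~\eqref{eq:finite}.\qed

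\end{document}
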